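\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{ques*}{Question}
\numberwithin{equation}{section}

\newcommand\pl{\partial}
\newcommand\oh{\frac{1}{2}}
\newcommand\dd{{\mathrm d}}
\newcommand\CC{\mathcal{C}}
\newcommand\CD{\mathcal{D}}
\newcommand\CL{\mathcal{L}}
\newcommand\CO{\mathcal{O}}
\newcommand\CR{\mathcal{R}}
\newcommand\CW{\mathcal{W}}
\newcommand\BC{\mathbb{C}}
\newcommand\BR{\mathbb{R}}
\newcommand\BS{\mathbb{S}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\fD{\mathfrak{D}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fm{\mathfrak{m}}
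\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}
\newcommand\ma{\mathsf{a}}
\newcommand\mc{\mathsf{c}}
\DeclareMathOperator{\sfa}{\mathsf f}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The Second Term of the Dirac Spectral Flow]{Dirac Spectral Flow on Odd Dimensional Manifolds:\\ The Second Term and the Field Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed Riemannian spin-c manifold of dimension $2m+1$ with a Dirac operator $D_0$, and let $a$ be a real $1$-form on $Y$. As $r\to\infty$, the spectral flow from $D_0$ to $D_r=D_0-\frac{ir}{2}\cl(a)$ has a leading term proportional to $r^{m+1}\int_Y a\wedge(\dd a)^m$.

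We determine the second term, with no hypothesis on the $1$-form, the metric or the dynamics. It is the sum of a Chern--Simons term, the total twist of the line field $\ker\dd a$, and an oscillating term which is an integral of the $\eta$-invariants of the closed field lines. This answers a question of Taubes and a question of Tsai. On a real analytic contact three manifold, we also determine the limit of the zero loci of the zero eigensections, in the interior of the support of their limiting mass.
\end{abstract}

\maketitle

\section{Introduction}

Taubes's solution of the three dimensional Weinstein conjecture \cite{T1} depends on the growth of the spectral flow of a Dirac operator that is perturbed by a large multiple of a $1$-form. He found the leading term in every odd dimension, and asked what comes after it \cite{T2}. Tsai \cite{Ts1} took up the problem for contact three manifolds, and asked which geometric quantity the next coefficient measures. This paper computes that coefficient for every smooth $1$-form and every metric.

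\subsection{Dirac operators and spectral flow}
Let $Y$ be a closed, connected, oriented Riemannian manifold of dimension $n=2m+1\geq3$. Fix a spin-c structure with spinor bundle $\BS$, and a unitary connection $A_0$ on its determinant line bundle. The Clifford action satisfies $\cl(u)^2=-|u|^2$. As in \cite{Ts1} for $m=1$, its sign is fixed by
\begin{align}\label{eq_conv}
-i\cl(e_0)=\sigma_1\cdots\sigma_m~,\qquad \sigma_j=i\cl(e_{2j-1})\cl(e_{2j})~,
\end{align}
for any oriented orthonormal basis $e_0,\ldots,e_{2m}$.

Given a smooth real $1$-form $a$, let $D_r=D_0-\frac{ir}{2}\cl(a)$ be the Dirac operator of $A_0-ira$. Write $\sfa_a(r)$ for the spectral flow from $D_0$ to $D_r$, with zero counted as a positive eigenvalue. Write $\bar\eta(D_r)=\oh(\eta(D_r)+\dim\ker D_r)$ for the reduced $\eta$-invariant. The Atiyah--Patodi--Singer theorem (\cite{APS}; see \cite[(1.6)]{T2} and \cite[(1.2)]{Ts1}) gives
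\begin{align}\label{eq_APS}\begin{split}
\sfa_a(r)&=\frac{r^{m+1}}{(4\pi)^{m+1}(m+1)!}\int_Ya\wedge(\dd a)^m\\
&\quad+\frac{r^m}{(4\pi)^{m+1}m!}\int_Ya\wedge iF_{A_0}\wedge(\dd a)^{m-1}+\bar\eta(D_r)+\CO(r^{m-1})~.
\end{split}\end{align}
The only non-local quantity on the right is $\bar\eta(D_r)$.

\subsection{Earlier results}
The following questions are the subject of this paper.
\begin{ques*}\
\begin{enumerate}
\item[(i)] (\cite{T2}, and \cite{Ts1} in the contact case.) What is the second term of $\sfa_a(r)$, and what is the geometry behind its coefficient?
\item[(ii)] (\cite{Ts1}.) On a contact three manifold, how are the zero loci of the elements of $\ker D_r$ related to the Reeb flow for large $r$?
\end{enumerate}
\end{ques*}

Taubes \cite{T2} proved that $\bar\eta(D_r)=\CO(r^p)$ for some $p<m+1$. For contact three manifolds with adapted metrics, Tsai obtained $\CO(r^{3/2}(\log r)^{-1/2})$ in \cite{Ts1}, and $\CO(r(\log r)^{9/2})$ for Thurston--Winkelnkemper forms in \cite{Ts2}. Savale proved $o(r^{m+1/2})$ for all $a$ and computed $\bar\eta(D_r)$ on certain circle bundles \cite{S1}. He then proved $\CO(r^m)$ for contact forms under a restriction on the metric \cite{S2}. Dai and Li \cite{DL} treat bundles of higher rank. The most precise general result is the following one.

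\begin{thmA}[Savale {\cite{S3}, \cite[Corollary 2]{S4}}]
Suppose that $a$ is a contact form, that the eigenvalues of $\dd a$ with respect to the metric are constant on $Y$, and that the closed Reeb orbits fill a set of measure zero. Then $r^{-m}\eta(D_r)$ converges to the integral of an explicit local expression in $\nabla\dd a$.
\end{thmA}

We remove all three hypotheses. Without the first, the rank of $\dd a$ may drop on an arbitrary closed set, and the gap above the lowest Landau level closes there. Without the second, the normal forms of \cite{S2,S3} are not available. Without the third, there is in general no limit.

\subsection{Field lines, twist and phase}\label{sub_lines}
Put $\omega=\oh\dd a$. Each tangent space has an oriented orthonormal basis in which
\begin{align}\label{eq_basis}
\omega=\sum_{j=1}^mb_j\,e^{2j-1}\wedge e^{2j}~,\qquad b_1\geq\cdots\geq b_m\geq0~.
\end{align}
Set $b=b_m$, $\Pf=b_1\cdots b_m$ and $\dd\mu=\Pf\,\dd{\rm vol}$. On the open set $Y_*=\{b>0\}$, the vector $v=e_0$ is independent of the basis and is smooth. Let $\theta$ be the dual $1$-form. The integral curves of $v$ are the \emph{field lines}. For a contact form they are the Reeb orbits. The \emph{twist} is the function
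\begin{align*}
\tau=\sum_{j=1}^m\dd\theta(e_{2j-1},e_{2j})\qquad\text{on }Y_*~.
\end{align*}

Let $\Pi$ be the set of $x\in Y_*$ whose field line $\gamma$ is closed, and has the identity as its linearized first return map. Almost every point of a closed field line lies in $\Pi$ (Lemma \ref{lem_typical}). For $x\in\Pi$, let $\ell(x)$ be the length of $\gamma$. The linearized flow trivializes $v^\perp$ along $\gamma$, and the Gram--Schmidt process then gives an orthonormal framing of $TY|_\gamma$. This framing identifies $\BS|_\gamma$ with $S\otimes\CL$, where $S=\BC^{2^m}$ is the standard Clifford module and $\CL$ is a square root of the determinant line. Let $e^{i\fh}$ be the holonomy of $A_0$ on $\CL$. It depends only on the homotopy class of the framing. The \emph{phase} of $\gamma$ is
\begin{align}\label{eq_phase}
\Phi_r(x)=\frac r2\int_\gamma a+\fh-\frac14\int_\gamma\tau\,\dd s\quad\in\BR/2\pi\BZ~.
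\end{align}

The operator $i\nabla_v+\frac r2a(v)-\frac14\tau$ on $\CL\to\gamma$ has spectrum $(\Phi_r+2\pi\BZ)/\ell$. Its reduced $\eta$-invariant is $\Theta(\Phi_r)$, where $\Theta$ is the $2\pi$-periodic function with $\Theta(y)=\oh-\frac{y}{2\pi}$ on $[0,2\pi)$. Define
\begin{align*}
Q_\epsilon(r)=\int_\Pi\Theta(\Phi_r+\epsilon)\,\frac{\dd\mu}{\ell}~.
\end{align*}
The Borel functions $\tau\Pf$ and $\Pf/\ell$ are bounded (\S\ref{sub_basic}), so all the integrals below converge. We set $\tau\Pf=0$ outside $Y_*$.

\subsection{Main results}
Together with (\ref{eq_APS}), the following theorem answers Question (i).

\begin{thmB}
Let $a$ be any smooth real $1$-form on $Y$. Define $\CR(r)$ by
\begin{align*}
\bar\eta(D_r)=\Big(\frac{r}{2\pi}\Big)^m\Big(-\frac1{8\pi}\int_{Y_*}\tau\,\dd\mu+\CR(r)\Big)~.
\end{align*}
\begin{enumerate}
\item[(i)] There is a positive function $\epsilon(r)\to0$ such that, as $r\to\infty$,
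$$ Q_{-\epsilon(r)}(r)-o(1)\leq\CR(r)\leq Q_{\epsilon(r)}(r)+o(1)~. $$
\item[(ii)] If the closed field lines fill a set of measure zero, then $\CR(r)\to0$.
\item[(iii)] If $\int_\gamma a\neq0$ almost everywhere on $\Pi$, for instance if $a$ is a contact form, then $\int_R^{R+1}|\CR(r)-Q_0(r)|\,\dd r\to0$ as $R\to\infty$.
\end{enumerate}
\end{thmB}

The shift by $\epsilon(r)$ allows for the jumps of $Q_0$. This way of stating a two-term formula is due to Safarov \cite{Saf} for scalar elliptic operators; see also Petkov and Popov \cite{PP}.

In dimension three, let $B$ be the vector field dual to $*\omega$. The total twist is then
$$ \int_{Y_*}\tau\,\dd\mu=\int_{\{B\neq0\}}\frac{\langle B,\curl B\rangle}{|B|}~. $$
Suppose further that $a$ is a contact form and that the metric is \emph{adapted}, that is, $|a|=1$ and $\dd a=2*a$. This is the setting of \cite{Ts1}. Then $\tau=2$, and in the sense of Theorem B,
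\begin{align*}
\sfa_a(r)&=\frac{r^2}{32\pi^2}\int_Ya\wedge\dd a+\frac{r}{16\pi^2}\int_Ya\wedge(iF_{A_0}-\dd a)\\
&\quad+\frac{r}{4\pi}\int_\Pi\Theta\Big(\frac{(r-1)\ell}{2}+\fh\Big)\frac{a\wedge\dd a}{\ell}+o(r)~.
\end{align*}
In this setting the case $\mu(\Pi)=0$ is covered by Theorem A. For the spin Dirac operator on the round $S^3$, the formula reads $\frac{r^2}8-\frac r4+\frac r2\Theta(\pi(r-1))$. Up to $\CO(1)$ this is $\sum_{1\leq k\leq(r-1)/2}k$, which counts the crossings of the eigenvalues $\frac{r-1}2-k$ of multiplicity $k$.

Theorem B is obtained by integrating a pointwise statement. Let $\{\psi_j\}$ be an orthonormal eigenbasis of $D_r$ with eigenvalues $\lambda_j$. The local spectral measure and the local $\eta$-invariant at $x$ are
\begin{align*}
\nu_{r,x}=\sum_j|\psi_j(x)|^2\,\delta_{\lambda_j}~,\qquad
\eta_r(x)=\frac2{\sqrt\pi}\int_0^\infty\!\!\int_\BR\lambda e^{-\rho^2\lambda^2}\,\dd\nu_{r,x}(\lambda)\,\dd\rho~.
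\end{align*}
Bismut and Freed \cite[\S2]{BF} proved that
\begin{align}\label{eq_BF}
\tr\big(De^{-tD^2}\big)(x,x)=\CO(t^\oh)\qquad\text{as }t\to0
\end{align}
for every twisted Dirac operator $D$ in odd dimensions. Hence $\eta_r(x)$ is well defined, and its integral over $Y$ is $\eta(D_r)$. Define the \emph{field line measure} by
\begin{align*}
\nu^\circ_{r,x}=\frac1\ell\sum_{k\in\BZ}\delta_{(\Phi_r+2\pi k)/\ell}\quad\text{if }x\in\Pi~,\qquad \nu^\circ_{r,x}=\frac{\dd\lambda}{2\pi}\quad\text{if }x\notin\Pi~.
\end{align*}

\begin{thmC}
Let $a$ be any smooth real $1$-form on $Y$.
\begin{enumerate}
\item[(i)] There is a constant $c$ such that $|\eta_r(x)|+\int(1+\lambda^2)^{-m-1}\dd\nu_{r,x}\leq cr^m$ for all $x\in Y$ and $r\geq c$.
\item[(ii)] For almost every $x$ and every continuous, rapidly decreasing $f$,
$$ \Big(\frac{2\pi}{r}\Big)^m\int f\,\dd\nu_{r,x}-\Pf(x)\int f\,\dd\nu^\circ_{r,x}\longrightarrow0~. $$
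\item[(iii)] For almost every $x\notin\Pi$, $(2\pi/r)^m\eta_r(x)\to-\frac1{4\pi}(\tau\Pf)(x)$.
\end{enumerate}
\end{thmC}

Assertion (i) is the domination that allows the other two to be integrated. For example, if $\mu(\Pi)=0$, then $D_r$ has $\frac{|I|}{2\pi}(\frac r{2\pi})^m\mu(Y)+o(r^m)$ eigenvalues in any bounded interval $I$. In dimension three, a bound for the density of zero modes that is linear in the field strength goes back to Erd\H{o}s and Solovej \cite{ES}.

\begin{rmk}
The proofs use only local primitives of $\omega$. Theorems B(i), B(ii) and C therefore hold, with the same proofs, for the Dirac operators on $\BS\otimes L^r$, where $L$ is any Hermitian line bundle with a connection of curvature $-i\omega$. In (\ref{eq_phase}), the term $\frac r2\int_\gamma a$ becomes the argument of the holonomy of $L^r$.
\end{rmk}

\subsection{Zero loci on contact three manifolds}
Let $a$ be a contact form on a three manifold with an adapted metric. Then $v$ is the Reeb vector field. Write a spinor as $\psi=(\alpha,\beta)$, where $\cl(v)$ acts by $i$ on $\alpha$ and by $-i$ on $\beta$. The \emph{zero current} of $\alpha$ is $Z(\alpha)=\frac1{2\pi}\dd\im(\dd\alpha/\alpha)$, computed in any local unitary trivialization. When $\alpha$ vanishes transversally, it is integration along the oriented curve $\alpha^{-1}(0)$. The next theorem addresses Question (ii) for real analytic data.

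\begin{thmD}
Suppose that $Y$, the contact form $a$, the adapted metric and $F_{A_0}$ are real analytic.
\begin{enumerate}
\item[(i)] Let $\psi_j=(\alpha_j,\beta_j)\in\ker D_{r_j}$ have unit norm, with $r_j\to\infty$ and $|\psi_j|^2\dd{\rm vol}\to\fm$ weakly. Then $\fm$ is Reeb invariant, and $4\pi r_j^{-1}Z(\alpha_j)\to\dd a$ as currents on the interior of the support of $\fm$.
\item[(ii)] Suppose that the Reeb flow is ergodic. Choose an orthonormal basis of $\ker D_r$ for each large $r$, and list these sections in order of increasing $r$. Along a subsequence of density one, $4\pi r_j^{-1}Z(\alpha_j)\to\dd a$ on all of $Y$.
\end{enumerate}
\end{thmD}

Since $\dd a=\iota_v(a\wedge\dd a)$, the limit is the average of the Reeb trajectories with respect to the contact volume. The restriction to the support in (i) is needed. On the round $S^3$ with its canonical connection, the zero eigensections $(z_1^k,0)$ vanish on a single Hopf circle. We do not know whether analyticity can be dropped. Theorem D is modeled on the theorem of Shiffman and Zelditch \cite{SZ} for holomorphic sections. Quantum ergodicity under an ergodic Reeb flow was proved for sub-Laplacians in \cite{CHT}, and for eigensections of $D_r$ in \cite{S4}.

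\begin{rmk}
The letter $c$ denotes positive constants which may change from line to line. They never depend on $r$. They do not depend on the point $x$, unless $x$ is said to be fixed.
\end{rmk}

\subsection{Contents of this paper}
\S\ref{sec_basic} collects some facts about field lines and spectral measures. The next three sections follow the local spectral measure through three ranges of length.

\S\ref{sec_heat} covers lengths up to $r^{-1/3}$. We rescale the heat kernel as in \cite{DLM,S2}. A dyadic decomposition in time then gives errors proportional to the density of states of the flat model, which is small where $\omega$ degenerates.

\S\ref{sec_comm} covers lengths up to a multiple of $b(x)$. States of small energy travel along $v$, so the coordinate in that direction has a positive commutator with $D_r$ in the sense of Mourre \cite{Mo}. It plays the role that microhyperbolicity has in \cite{S2}. A complex deformation of Aguilar--Combes type \cite{AC} turns it into smoothness of a spectral density, and no normal form is needed.

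\S\ref{sec_prop} covers all bounded lengths by means of Gaussian wave packets, and proves Theorems B and C. Theorem D is proved in \S\ref{sec_zero}. Two explicit computations are left to the appendix.

\section{Field Lines and Spectral Measures}\label{sec_basic}
Replacing $(r,a)$ by $(Kr,a/K)$ does not affect Theorems B and C. We may thus assume that $b_1\leq1$. Fix an even function $\chi\in\CC_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\oh,\oh]$. Put $\hat f(t)=\int f(\lambda)e^{-it\lambda}\dd\lambda$ and $\langle y\rangle=(1+|y|^2)^\oh$. Hermitian products are linear in the first variable.

\subsection{Some basic identities}\label{sub_basic}
In a basis as in (\ref{eq_basis}), define the bounded quantities
\begin{align}\label{eq_tj}
\ft_j=(\nabla_{e_{2j-1}}\omega)(e_0,e_{2j-1})+(\nabla_{e_{2j}}\omega)(e_0,e_{2j})~.
\end{align}
On $Y_*$, the derivative of $\omega(v,\cdot)=0$ is $\omega(\nabla_uv,\cdot)=-(\nabla_u\omega)(v,\cdot)$. It gives $|\nabla v|\leq c/b$ and $\ft_j=b_j\,\dd\theta(e_{2j-1},e_{2j})$. Hence
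\begin{align}\label{eq_tauPf}
\tau\Pf=\sum_j\ft_j\prod_{i\neq j}b_i~.
\end{align}
The function $b$ is Lipschitz. So in geodesic coordinates at $x$, the component of $v$ along $v(x)$ is positive on the ball of radius $b(x)/c$. No closed field line fits in this ball, and therefore
\begin{align}\label{eq_length}
\ell(x)\geq b(x)/c~.
\end{align}

Let $\Gamma=-i\cl(v)$. It is a self-adjoint involution over $Y_*$. The Leibniz rule gives $D_r\cl(v)+\cl(v)D_r=-2\nabla_v-\dv v+\cl(\dd\theta)$, where $\nabla$ is the connection of $A_0-ira$. Thus the part of $D_r$ which commutes with $\Gamma$ is
\begin{align}\label{eq_even}
\tfrac12(D_r+\Gamma D_r\Gamma)=i\Gamma\big(\nabla_v+\tfrac12\dv v-\tfrac12\cl(\dd\theta)\big)~.
\end{align}

The \emph{flat model} at $x$ is the following operator on $\BR^n$. Let $\mc_0,\ldots,\mc_{2m}$ be the Clifford matrices on $S$, and let
\begin{gather*}
\ma^{(1)}=\oh\sum_jb_j(y_{2j-1}\dd y_{2j}-y_{2j}\dd y_{2j-1})~,\\
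\nabla^0=\dd-i\ma^{(1)}~,\qquad\CD_0=\sum_j\mc_j\nabla^0_j~.
\end{gather*}
Here too we write $\Gamma=-i\mc_0$. Since $(\nabla^0)^*\nabla^0\geq\sum b_j$, the convention (\ref{eq_conv}) gives
\begin{align}\label{eq_gap}
\CD_0^2=(\nabla^0)^*\nabla^0-\sum_jb_j\sigma_j\geq\sum_jb_j(1-\sigma_j)\geq b\,(1-\Gamma)~.
\end{align}
With $u_j=(y_{2j-1},y_{2j})$, Mehler's formula \cite[\S4.2]{BGV} reads
\begin{align}\label{eq_Mehler}\begin{split}
e^{-t\CD_0^2}(y,0)&=\frac{e^{-y_0^2/4t}}{\sqrt{4\pi t}}\prod_jk^j_t(u_j)\,e^{tb_j\sigma_j}~,\\
k^j_t(u)&=\frac{b_j}{4\pi\sinh(tb_j)}\exp\Big(-\frac{b_j}4\coth(tb_j)|u|^2\Big)~.
\end{split}\end{align}
Such expressions are extended to $b_j=0$ by continuity.

\subsection{Typical points}
\begin{lem}\label{lem_typical}
Almost every $x\in Y$ is of one of the following types.
\begin{enumerate}
\item[(a)] $x\in Y_*$, and its field line is defined for all time and is not closed.
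\item[(b)] $x\in\Pi$.
\item[(c)] $b(x)=0$, and there are coordinates $y$ centered at $x$ in which $\omega$ is constant up to $\CO(|y|^2)$.
\end{enumerate}
\end{lem}
\begin{proof}
The vector field $\Pf\cdot v$ is dual to $*\omega^m/m!$. It is thus smooth and divergence free on $Y$. By Poincar\'e recurrence, almost every field line crosses some flow box infinitely often in both directions. Such a field line is defined for all time.

Let $\phi_s$ be the flow of $v$. Suppose that $\phi_{s_0}(x_0)=x_0$, and that $\dd\phi_{s_0}$ is not the identity on $T_{x_0}Y/\BR v$. There is then a local function $u$ with $v(u)=0$ and $\dd(u\circ\phi_{s_0}-u)\neq0$ at $x_0$. If $(x,s)$ is near $(x_0,s_0)$ and $\phi_s(x)=x$, then $x$ lies on the hypersurface $\{u\circ\phi_{s_0}=u\}$. Countably many such neighborhoods cover all these pairs $(x_0,s_0)$. So the points of closed field lines outside $\Pi$ form a null set.

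Let $k<m$. The form $\omega^{k+1}$ vanishes on the set where $\omega$ has rank $2k$, so its first derivatives vanish at almost every point $x$ of that set. Take coordinates $(y',y'')$ at such a point with $\ker\omega(x)=\{y'=0\}$. The linear part $\omega^{(1)}$ of $\omega$ satisfies $\omega(x)^k\wedge\omega^{(1)}=0$. This means that it restricts to zero on each plane $\{y'=\text{constant}\}$. Write $\omega^{(1)}=\dd\xi$, where $\xi$ has quadratic coefficients. After subtracting the differential of a cubic polynomial, $\xi$ has no $\dd y''$ components. Then $\xi=\iota_X\omega(x)$ for a quadratic vector field $X$. Pulling back by $y\mapsto y-X(y)$ removes $\omega^{(1)}$.
\end{proof}

\subsection{Comparison of spectral measures}
For a positive measure $\nu$ on $\BR$ and $\rho>0$, put
$$ \|\nu\|_\rho=\int\langle\rho\lambda\rangle^{-n-1}\dd\nu(\lambda)~. $$
Two positive tempered measures are said to \emph{agree up to time $T$} if they give the same integral to every $f$ with $\hat f\in\CC_c^\infty(-T,T)$. By finite propagation speed, the local spectral measures at $x$ of two operators agree up to time $T$ if both equal the same Dirac operator on the geodesic ball of radius $T$ about $x$.

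\begin{lem}\label{lem_compare}
Suppose that $\nu$ and $\nu'$ agree up to time $2T$, and that $0<\rho\leq T$. Then $\|\nu'\|_\rho\leq c\|\nu\|_\rho$, and for any Schwartz function $f$,
$$ \Big|\int f(\rho\lambda)\,\dd(\nu-\nu')\Big|\leq c\|\nu\|_\rho\sum_{j\leq n+1}\int_{|t|\geq T/\rho}|\hat f^{(j)}(t)|\,\dd t~. $$
\end{lem}
\begin{proof}
Fix a non-zero $\varphi\geq0$ with $\hat\varphi\in\CC_c^\infty(-1,1)$. Then $\|\nu\|_\rho$ is comparable to $\iint\langle u\rangle^{-n-1}\varphi(\rho\lambda-u)\,\dd\nu(\lambda)\,\dd u$, and this integral is the same for $\nu'$. For the second assertion, $\hat f$ may be replaced by $(1-\chi(\rho t/2T))\hat f(t)$. The inverse transform of this function is at most $c\langle\lambda\rangle^{-n-1}$ times the stated sum.
\end{proof}

\section{The Heat Kernel}\label{sec_heat}

\subsection{The rescaled operator}\label{sub_rescale}
Let $x\in Y$. Take the geodesic coordinates of a basis as in (\ref{eq_basis}). Trivialize $TY$ and $\BS$ by radial parallel transport, and multiply sections by the square root of the volume density. Then
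\begin{align}\label{eq_local}
D_r=\oh\sum_j\big\{\mc^j(y),\,\pl_j-ir\ma_j(y)\big\}+V(y)~,
\end{align}
where braces denote the anticommutator. Here $\mc^j=\cl(\dd y_j)$, the $1$-form $\ma$ is the radial primitive of $\omega$, and $V$ is Hermitian. These coefficients are independent of $r$, and
\begin{align}\label{eq_orders}
\mc^j-\mc_j=\CO(|y|^2)~,\qquad\ma-\ma^{(1)}=\CO(|y|^2)~,\qquad V=\CO(|y|)~.
\end{align}
The \emph{truncation at radius $R$} is obtained by multiplying the three quantities in (\ref{eq_orders}) by $\chi(|y|/2R)$. For small $R$ it is an elliptic operator on $\BR^n$ with propagation speed at most $2$. It is essentially self-adjoint by \cite{Ch}.

In this section we truncate at a small fixed radius, and keep the notation for the coefficients. For $0\leq h\leq1$, let
\begin{align}\label{eq_Dh}
\CD_h=\oh\sum_j\big\{\mc^j(hy),\nabla^h_j\big\}+hV(hy)~,\qquad\nabla^h_j=\pl_j-ih^{-1}\ma_j(hy)~.
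\end{align}
This family is smooth in $h$, and $\CD_0$ is the flat model. For $h=r^{-1/2}$, it is $hD_r$ in dilated coordinates on a ball of radius $1/(ch)$. Its local spectral measure at the origin then agrees up to time $1/(ch)$ with the measure $\nu$ defined by
$$ \int f\,\dd\nu=h^n\int f(h\lambda)\,\dd\nu_{r,x}(\lambda)~. $$
In these units, the size $r^m$ becomes $h$. Let
$$ \eta^\rho=\frac2{\sqrt\pi}\int_0^\rho\!\int\lambda e^{-\sigma^2\lambda^2}\dd\nu(\lambda)\,\dd\sigma~. $$
With $\erfc(y)=\frac2{\sqrt\pi}\int_y^\infty e^{-u^2}\dd u$ and $\sign(0)=0$, we have for every $\rho>0$
\begin{align}\label{eq_split}
h^n\eta_r(x)=\eta^\rho+\int\sign(\lambda)\erfc(\rho|\lambda|)\,\dd\nu~.
\end{align}

\subsection{Weighted estimates}
Let $\rho\geq1$. For a vector or matrix valued function $\psi$, write $\psi\prec_\rho M$ if
$$ \big\|\langle y/\rho\rangle^k(\nabla^0)^s\psi\big\|_{L^2}\leq c_{k,s}M\qquad\text{for all }k,s\geq0~. $$
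For an operator $P$, write $P\prec_\rho M$ if each of these seminorms of $P\psi$ is at most $cM$ times a finite sum of seminorms of $\psi$. All constants are independent of $x$, $h$ and $\rho$. For functions, $\psi\prec_{\rho'}M$ implies $\psi\prec_\rho M$ when $\rho'\leq\rho$.

Since $h^{-1}\ma_j(hy)=\int_0^1y\cdot(\pl\ma_j)(shy)\,\dd s$, the function $\pl_h^l\nabla_j^h$ and all its $y$-derivatives are $\CO(\langle y\rangle^{l+1})$ for $l\geq1$. In particular, $\nabla^0$ may be replaced by $\nabla^h$ in the definition of $\prec_\rho$ whenever $h\leq\rho^{-2}$. Set
$$ U_h(\rho)=e^{-\rho^2\CD_h^2/3}(\,\cdot\,,0)~,\qquad N(\rho)=b\rho^{-1}+\rho^{-3}~,\qquad b=b(x)~. $$

\begin{lem}\label{lem_wave}
Suppose that $f$ is a Schwartz function, $\rho\geq1$ and $0\leq h\leq\rho^{-2}$.
\begin{enumerate}
\item[(i)] $f(\rho'\CD_h)\prec_\rho1$ for $0\leq\rho'\leq\rho$, and $\pl_h^lf(\rho\CD_h)\prec_\rho\rho^{3l}$ for each $l$.
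\item[(ii)] If $\rho\leq2$, then $\pl_h^lU_h(\rho)\prec_\rho1$ for each $l$.
\end{enumerate}
\end{lem}
\begin{proof}
For $s\in\BZ$, let $H^s$ be the Sobolev space of $\nabla^h$. For $k\geq0$, let $H^{s,k}$ have the norm $\|\langle y/\rho\rangle^k\psi\|_{H^s}$. The curvature of $\nabla^h$ and the other coefficients of $\CD_h$ are uniformly bounded, with all derivatives. Each unit ball therefore has a gauge in which $\CD_h$ is elliptic with uniform bounds, and
\begin{align}\label{eq_elliptic}
\|\psi\|_{H^{s+1,k}}\leq c\big(\|\CD_h\psi\|_{H^{s,k}}+\|\psi\|_{H^{s,k}}\big)~.
\end{align}
It follows that the $H^s$ norm is equivalent to $\|\langle\CD_h\rangle^s\psi\|_{L^2}$, so $e^{it\CD_h}$ is uniformly bounded on $H^s$. The commutator $[\CD_h,\langle y/\rho\rangle^k]$ is $\rho^{-1}\langle y/\rho\rangle^{k-1}$ times a matrix with bounded derivatives. By Duhamel's formula and induction on $k$, the norm of $e^{it\CD_h}$ on $H^{s,k}$ is at most $c\langle t/\rho\rangle^k$.

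For $l\geq1$, the operator $\pl_h^l\CD_h$ maps $H^{s+1,k+l+1}$ to $H^{s,k}$ with norm at most $c\rho^{l+1}$. Iterate the formula
\begin{align}\label{eq_Duhamel}
\pl_he^{it\CD_h}=i\int_0^te^{i(t-t')\CD_h}(\pl_h\CD_h)e^{it'\CD_h}\,\dd t'~.
\end{align}
Since $\rho^{l+2}\leq\rho^{3l}$, the norm of $\pl_h^le^{it\rho\CD_h}:H^{s+l,k+2l}\to H^{s,k}$ is at most $\rho^{3l}$ times a polynomial in $|t|$. Integration against $\hat f(t)$ proves (i).

The Dirac mass at the origin is bounded in $H^{-n,k}$ for each $k$. By (\ref{eq_elliptic}), a heat operator with time comparable to $1$ maps $H^{s,k}$ to $H^{s',k}$ for all $s$ and $s'$. Write $e^{-\rho^2\CD_h^2/3}$ as a product of $l+1$ equal factors. Each term of its $l$-th derivative contains an undifferentiated factor, and (ii) follows.
\end{proof}

\begin{lem}\label{lem_U}
If $\rho\geq1$ and $0\leq h\leq\rho^{-3}$, then $\pl_h^lU_h(\rho)\prec_\rho\rho^{3l}N(\rho)^\oh$ for $l=0,1,2$.
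\end{lem}
\begin{proof}
By (\ref{eq_Mehler}), $U_0(\rho)$ is a constant matrix times $\exp(-g_0y_0^2-\sum g_j|u_j|^2)$. Here $g_0$ is comparable to $\rho^{-2}$, and $g_j$ to $b_j+\rho^{-2}$. Its squared norm is at most $c\rho^{-1}\prod_j(b_j+\rho^{-2})\leq cN(\rho)$. Hence $U_0(\rho)\prec_\rho N(\rho)^\oh$.

Let $\rho_j=2^{-j}\rho$, and choose $p$ with $1\leq\rho_p<2$. Let $P_j^h=\exp(-\rho_j^2\CD_h^2)$, so that $U_h(\rho_{j-1})=P^h_jU_h(\rho_j)$. The product $E_j=P_1^h\cdots P_{j-1}^h$ is a single heat operator with time at most $\rho^2$. Thus $E_j\prec_\rho1$, uniformly in $j$. We have
\begin{align}\label{eq_tele}
U_h(\rho)-U_0(\rho)=\sum_{j=1}^pE_j(P_j^h-P_j^0)U_0(\rho_j)+E_{p+1}\big(U_h(\rho_p)-U_0(\rho_p)\big)~.
\end{align}
By Lemma \ref{lem_wave} at the scale $\rho_j$, the $j$-th term is $\prec_\rho h\rho_j^3N(\rho_j)^\oh$. The last term is $\prec_\rho h$. Since $N(\rho_j)\leq8^jN(\rho)$, the sum is $\prec_\rho h\rho^3N(\rho)^\oh$. This proves the case $l=0$. With a dot for $\pl_h$, the same recursion gives
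\begin{align*}
\dot U_h(\rho)&=\sum_jE_j\dot P^h_jU_h(\rho_j)+E_{p+1}\dot U_h(\rho_p)~,\\
\ddot U_h(\rho)&=\sum_jE_j\big(\ddot P^h_jU_h(\rho_j)+2\dot P^h_j\dot U_h(\rho_j)\big)+E_{p+1}\ddot U_h(\rho_p)~.
\end{align*}
The cases $l=1$ and $l=2$ follow in turn from $\sum_j\rho_j^{3l}N(\rho_j)^\oh\leq c\rho^{3l}N(\rho)^\oh$.
\end{proof}

\subsection{Expansion of the heat traces}
Let $\Lambda(y)=\coth y-y^{-1}$. This function increases from $\Lambda(0)=0$, and $0\leq1-\Lambda(y)\leq y^{-1}$.

\begin{prop}\label{prop_heat}
Suppose that $h=r^{-1/2}$ is small and $1\leq\rho\leq h^{-1/3}$. Then, uniformly in $x$,
\begin{align}
\|\nu\|_\rho&\leq cN(\rho)~,\label{eq_h1}\\
\int e^{-\rho^2\lambda^2}\dd\nu&=\frac1{2\sqrt\pi\rho}\prod_j\frac{b_j\coth(\rho^2b_j)}{2\pi}+\CO\big(h\rho^3N(\rho)\big)~,\label{eq_h2}\\
\eta^\rho&=-\frac{h}{2(2\pi)^{m+1}}\sum_j\ft_j\,\Lambda(\rho^2b_j)\prod_{i\neq j}b_i+\CO\big(h^2\rho^6N(\rho)\big)~.\label{eq_h3}
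\end{align}
\end{prop}
\begin{proof}
For $p=0,1$, let $G_p(\sigma,h)=\tr\big((\sigma\CD_h)^pe^{-\sigma^2\CD_h^2}\big)(0,0)$.

(\emph{Step 1: $\sigma\geq1$})\; With $f(\lambda)=\lambda^pe^{-\lambda^2/3}$, we have
\begin{align}\label{eq_G}
G_p(\sigma,h)=\big\langle f(\sigma\CD_h)U_h(\sigma),U_h(\sigma)\big\rangle~.
\end{align}
Lemmas \ref{lem_wave} and \ref{lem_U} give $|\pl_h^lG_p|\leq c\sigma^{3l}N(\sigma)$ for $l\leq2$ and $h\leq\sigma^{-3}$.

(\emph{Step 2: $\sigma\leq1$})\; A dilation carries $\sigma\CD_h$ to the operator (\ref{eq_Dh}) with $(h,\ma)$ replaced by $(\sigma h,\sigma^2\ma)$. The proof of Lemma \ref{lem_wave} with $\rho=1$ applies to this family, with derivatives in both parameters. So $\sigma^nG_p(\sigma,h)$ is smooth on $[0,1]^2$, with bounds independent of $x$. In particular, $G_0\leq c\sigma^{-n}$. For $h>0$, the operator $\CD_h$ is a Dirac operator near the origin. Hence $G_1(\sigma,h)=\CO(\sigma^2)$ by (\ref{eq_BF}) and Lemma \ref{lem_compare}. Taylor's theorem in $\sigma$ now gives $|\pl_h^2G_1|\leq c\sigma^2$.

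(\emph{Step 3: the coefficients})\; It is shown in \S\ref{apx_variation} that
\begin{align}\label{eq_first}
G_1(\sigma,0)=0~,\qquad\pl_hG_1(\sigma,0)=-\frac{\Pf}{4\sqrt\pi(2\pi)^m}\,\sigma^2\sum_j\ft_j\,\Lambda'(\sigma^2b_j)~.
\end{align}
Expand $G_1$ to first order in $h$, and integrate against $\frac2{\sqrt\pi}\frac{\dd\sigma}\sigma$ over $(0,\rho)$. The result is (\ref{eq_h3}) for the spectral measure of $\CD_h$. Step 1 and (\ref{eq_Mehler}) give (\ref{eq_h2}) for this measure. Its norm $\|\cdot\|_\rho$ is at most $c\sum_{k\geq0}2^{-k(n+1)}G_0(2^{-k}\rho,h)$, and $G_0(2^{-k}\rho,h)\leq c2^{kn}N(\rho)$. This gives (\ref{eq_h1}).

Finally, Lemma \ref{lem_compare} transfers (\ref{eq_h1}) to $\nu$. It also shows that passing to $\nu$ changes $G_p(\sigma,h)$ by $\CO((h\sigma)^k(1+\sigma^{-n}))$ for every $k$. This is absorbed by the error terms.
\end{proof}

\subsection{Degenerate points}
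At a point of type (c), the flat model remains accurate beyond $\rho=h^{-1/3}$.

\begin{prop}\label{prop_deg}
Fix a point $x$ of type (c). Then
$$ |\eta_r(x)|+\int\langle\lambda\rangle^{-n-1}\dd\nu_{r,x}=\CO(r^{m-1/8})~. $$
\end{prop}
\begin{proof}
Here $N(\rho)=\rho^{-3}$. Repeat the construction of \S\ref{sub_rescale} in the coordinates of Lemma \ref{lem_typical}(c), after a linear change that makes $\pl_j=e_j$ at the origin. Now $\mc^j-\mc_j=\CO(|y|)$ and $V=\CO(1)$, which suffices for Lemma \ref{lem_wave}. On the other hand, $\ma-\ma^{(1)}=\CO(|y|^3)$. So $\pl_h\nabla^h$ vanishes at $h=0$, and is $\CO(h\langle y\rangle^3)$ with all derivatives.

For $h\leq\rho^{-2}$ it follows that $\pl_h\CD_h\prec_\rho\rho$. By (\ref{eq_Duhamel}), $\pl_hf(\rho\CD_h)\prec_\rho\rho^2$. The identity (\ref{eq_tele}) then gives $U_h(\rho)-U_0(\rho)\prec_\rho h\rho^{1/2}$. By (\ref{eq_G}), $G_p(\rho,h)-G_p(\rho,0)=\CO(h/\rho)$. As in the last proof, we obtain for $1\leq\rho\leq h^{-1/2}$
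$$ \|\nu\|_\rho\leq c\rho^{-3}~,\qquad\Big|\int\rho\lambda e^{-\rho^2\lambda^2}\dd\nu\Big|\leq ch/\rho~. $$

Since $b_m=0$, the main term of (\ref{eq_h3}) vanishes. So $\eta^\rho=\CO(h^{5/4})$ at $\rho=h^{-1/4}$. By the second inequality above, the same bound holds at $\rho=h^{-1/2}$. There $\|\nu\|_\rho\leq ch^{3/2}$, and the proposition follows from (\ref{eq_split}).
\end{proof}

\section{Pointwise Estimate on the Spectral Asymmetry}\label{sec_comm}
In this section $x\in Y_*$, $b=b(x)$ and $h=r^{-1/2}$. We assume that
$$ \varepsilon=hb^{-3/2}\leq\varepsilon_0~. $$
Two small constants will be chosen, first $\delta$ and then $\varepsilon_0$. Both are independent of $x$. By (\ref{eq_length}), we may require that $\ell>\delta b$ on $\Pi$.

Let $\tilde\CD$ be the operator (\ref{eq_Dh}), with the truncation now made at radius $2\delta b$. Let $\tilde\nu$ be its local spectral measure at the origin. Then $\nu$ and $\tilde\nu$ agree up to time $2T$, where
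$$ T=\delta b/h=\delta\varepsilon^{-1}b^{-1/2}~. $$

\subsection{A positive commutator}
Put $H=b^{-1/2}\tilde\CD$ and $z=b^{1/2}y_0$. Then $[H,z]=i\Upsilon$, where $\Upsilon=-i\mc^0(hy)$ is a Hermitian matrix function with $|\Upsilon|\leq2$.

\begin{lem}\label{lem_Mourre}
If $\delta$ and $\varepsilon_0$ are small, then $\langle\Upsilon\psi,\psi\rangle\geq\oh\|\psi\|^2-c\|H\psi\|^2$ for all $\psi$ in the domain of $H$.
\end{lem}
\begin{proof}
By (\ref{eq_orders}), the truncated coefficients satisfy
$$ |\mc^j-\mc_j|+|\dd\ma-\omega(x)|\leq c\delta b~,\qquad|\pl\mc^j|+|\pl\,\dd\ma|+|V|\leq c $$
on all of $\BR^n$, with $c$ independent of $\delta$. The Weitzenb\"ock formula for $\sum\mc_j\nabla^h_j$ then gives $\|\nabla^h\psi\|\leq c(\|\tilde\CD\psi\|+\|\psi\|)$.

Suppose first that $\psi$ is supported in a ball of radius $h^{-1/3}$. On this ball, $\mc^j(hy)$ and the curvature of $\nabla^h$ vary by $\CO(h^{2/3})$. Freeze both at the center. This gives a flat Dirac operator $\CD'$ with constant field, whose connection differs from $\nabla^h$ by $\CO(h^{1/3})$ on the ball. Hence
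$$ \|\CD'\psi\|\leq c\|\tilde\CD\psi\|+ch^{1/3}\|\psi\|~. $$
In the frozen orthonormal frame, the field of $\CD'$ is within $c\delta b$ of $\omega(x)$. So its eigenvalue $b_m$ is at least $b/2$, and its unit kernel vector is within $c\delta$ of $e_0$. The corresponding involution $\Gamma'$ thus satisfies $|\Gamma'-\Upsilon|\leq c\delta$. By (\ref{eq_gap}), $\frac b2\langle(1-\Gamma')\psi,\psi\rangle\leq\|\CD'\psi\|^2$. Since $h^{2/3}/b=\varepsilon^{2/3}$,
\begin{align}\label{eq_M}
\langle(1-\Upsilon)\psi,\psi\rangle\leq c\|H\psi\|^2+c(\delta+\varepsilon^{2/3})\|\psi\|^2~.
\end{align}

For general $\psi$, take functions $\chi_k$ supported in such balls with $\sum\chi_k^2=1$ and $\sum|\dd\chi_k|^2\leq ch^{2/3}$. Then $\sum\|H\chi_k\psi\|^2\leq2\|H\psi\|^2+c\varepsilon^{2/3}\|\psi\|^2$. Summing (\ref{eq_M}) over the $\chi_k\psi$ proves the lemma.
\end{proof}

\begin{lem}\label{lem_density}
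There is a constant $\kappa>0$ such that, on $|\lambda|\leq\kappa b^{1/2}$, the measure $\tilde\nu$ has a smooth density $w$ with $|w^{(j)}|\leq c_jb^{1-j/2}$ for every $j$.
\end{lem}
\begin{proof}
Fix a real function $f$ with $\hat f\in\CC_c^\infty(-1,1)$ and $f\geq\oh$ on $[-1,1]$. Let $\phi=f(H)(\,\cdot\,,0)$, regarded as a collection of column vectors. It is supported in $|z|\leq2$. By (\ref{eq_h1}) and Lemma \ref{lem_compare},
\begin{align}\label{eq_mass}
\|\phi\|^2\leq c\|\tilde\nu\|_{b^{-1/2}}\leq cb^{3/2}~.
\end{align}
Let $\kappa\in(0,\frac13)$ and $\im\lambda<-2\kappa$. For imaginary $\zeta$, conjugation by the unitary operator $e^{\zeta z}$ gives
\begin{align}\label{eq_boost}
\big\langle(H-\lambda)^{-1}\phi,\phi\big\rangle=\big\langle(H+i\zeta\Upsilon-\lambda)^{-1}e^{-\zeta z}\phi,\,e^{\bar\zeta z}\phi\big\rangle~.
\end{align}
The right hand side is holomorphic on $|\zeta|\leq\kappa$. So the identity holds for $\zeta=\kappa$.

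Now let $\lambda$ lie in $\Delta=\{|\lambda|<3\kappa,\ \im\lambda<\kappa/8\}$. Suppose that $\|\psi\|=1$ and $\|(H+i\kappa\Upsilon-\lambda)\psi\|\leq\kappa/16$. Then $\|H\psi\|\leq6\kappa$. For small $\kappa$, Lemma \ref{lem_Mourre} gives $\langle\Upsilon\psi,\psi\rangle\geq\frac14$. Hence $\im\langle(H+i\kappa\Upsilon-\lambda)\psi,\psi\rangle\geq\kappa/8$, which is a contradiction. The same argument applies to the adjoint. Therefore $H+i\kappa\Upsilon-\lambda$ has an inverse of norm at most $16/\kappa$.

It follows that (\ref{eq_boost}) continues holomorphically from the lower half plane to $\Delta$, where it is bounded by $cb^{3/2}$. By Stone's formula and Cauchy's estimates, the spectral measure of $\phi$ has a density on $[-\kappa,\kappa]$ whose derivatives are all $\CO(b^{3/2})$. Divide by $f^2$ and rescale by $b^{1/2}$.
\end{proof}

Let $\rho\geq b^{-1/2}$. Let $F$ be a bounded, rapidly decreasing function with $\int F\lambda^j\dd\lambda=0$ for $j<p$. Use the Taylor expansion of $w$ on $|\lambda|\leq\kappa b^{1/2}$, and (\ref{eq_mass}) elsewhere. This gives
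\begin{align}\label{eq_moments}
\|\tilde\nu\|_\rho\leq cb/\rho~,\qquad\Big|\int F(\rho\lambda)\,\dd\tilde\nu\Big|\leq c_F\,b^{3/2}(\rho b^{1/2})^{-p-1}~.
\end{align}

\subsection{Reduction to bounded eigenvalues}
Let $\Sigma$ be the odd function with $\hat\Sigma(t)=\frac2{it}(1-\chi(t))$. It is the difference between $\sign$ and a mollification of $\sign$. It is rapidly decreasing, and it is smooth except for a jump from $-1$ to $1$ at the origin.

\begin{prop}\label{prop_reduce}
If $\varepsilon\leq\varepsilon_0$, then $\int\langle\delta b\lambda\rangle^{-n-1}\dd\nu_{r,x}\leq cr^m$, and
\begin{align}\label{eq_reduce}
\eta_r(x)=-\frac{r^m\,\tau\Pf}{2(2\pi)^{m+1}}+\int\Sigma(\delta b\lambda)\,\dd\nu_{r,x}+\CO\big(r^m\varepsilon^{1/11}\big)~,
\end{align}
uniformly in $x$. Moreover, for fixed $x\in Y_*$ and $\hat f\in\CC_c^\infty(-\delta b,\delta b)$,
\begin{align}\label{eq_short}
\lim_{r\to\infty}r^{-m}\int f\,\dd\nu_{r,x}=\frac{\Pf(x)}{(2\pi)^{m+1}}\int f\,\dd\lambda~.
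\end{align}
\end{prop}
\begin{proof}
By Lemma \ref{lem_compare} and (\ref{eq_moments}), $\|\nu\|_T\leq cb/T\leq ch$. This is the first assertion.

(\emph{Step 1: short lengths})\; Put $\rho=b^{-1/2}\varepsilon^{-2/11}$. For small $\varepsilon_0$, we have $4\rho\leq h^{-1/3}=b^{-1/2}\varepsilon^{-1/3}$ and $\rho\leq T$. The error in (\ref{eq_h3}) is at most $ch^2b\rho^5=ch\varepsilon^{1/11}$. Also $1-\Lambda(\rho^2b_j)\leq\varepsilon^{4/11}$. By (\ref{eq_tauPf}), each of $\eta^\rho$, $\eta^{2\rho}$ and $\eta^{4\rho}$ equals
\begin{align}\label{eq_step1}
-\frac{h\,\tau\Pf}{2(2\pi)^{m+1}}+\CO(h\varepsilon^{1/11})~.
\end{align}

(\emph{Step 2: intermediate lengths})\; Let $(k_0,k_1,k_2)=\frac1{45}(1,-20,64)$. Then $\sum k_j=1$ and $\sum4^{-j}k_j=\sum16^{-j}k_j=0$. The odd function
$$ F(\lambda)=\sign(\lambda)\sum_{j=0}^2k_j\erfc(2^j|\lambda|) $$
therefore has vanishing moments of order less than $5$. By (\ref{eq_split}), $h^n\eta_r(x)$ is the sum of (\ref{eq_step1}) and $\int F(\rho\lambda)\dd\nu$. Since $b^{3/2}=h/\varepsilon$, (\ref{eq_moments}) gives
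$$ \int F(\rho\lambda)\,\dd\tilde\nu=\CO(h\varepsilon^{1/11})~,\qquad\int\Sigma(T\lambda)\,\dd\tilde\nu=\CO(h\varepsilon)~. $$
The function $F(\lambda)-\Sigma(T\lambda/\rho)$ is a Schwartz function, with Fourier transform
$$ \frac2{it}\Big(\chi(\rho t/T)-\sum_jk_j\,e^{-t^2/4^{j+1}}\Big)~. $$
Only the Gaussians remain on $|t|\geq T/\rho=\delta\varepsilon^{-9/11}$. By Lemma \ref{lem_compare}, the integral of $F(\rho\lambda)-\Sigma(T\lambda)$ against $\nu-\tilde\nu$ is $\CO(b^{3/2}\varepsilon^2)$. Hence
$$ \int F(\rho\lambda)\,\dd\nu=\int\Sigma(T\lambda)\,\dd\nu+\CO(h\varepsilon^{1/11})~, $$
and (\ref{eq_reduce}) follows.

(\emph{Step 3: the density at zero})\; Fix $x$, and take $\rho=h^{-1/4}$ in (\ref{eq_h2}). By Lemma \ref{lem_compare}, $\rho\int e^{-\rho^2\lambda^2}\dd\tilde\nu\to\Pf/(2\sqrt\pi(2\pi)^m)$. By Lemma \ref{lem_density} and (\ref{eq_mass}), the same quantity is $\sqrt\pi\,w(0)+o(1)$. So $w(0)\to\Pf/(2\pi)^{m+1}$. For $f$ as in (\ref{eq_short}),
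$$ r^{-m}\int f\,\dd\nu_{r,x}=h^{-1}\int f(\lambda/h)\,\dd\tilde\nu=w(0)\int f\,\dd\lambda+o(1)~, $$
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C(i)]
Where $b\geq(h/\varepsilon_0)^{2/3}$, the assertion follows from Proposition \ref{prop_reduce}. Elsewhere, take $\rho=h^{-1/3}$. Then $N(\rho)\leq ch$, and the assertion follows from (\ref{eq_split}), (\ref{eq_h1}) and (\ref{eq_h3}).
\end{proof}

\section{The Spectral Flow}\label{sec_prop}
It remains to evaluate the integral in (\ref{eq_reduce}). Fix a point $x$ of type (a) or (b), and put $d_r=(r/2\pi)^m\Pf(x)$. For $\varphi\in\CC_c^\infty(\BR)$, let
$$ \mathrm{ev}_r(\varphi)=\varphi(0)\quad\text{for type (a)}~,\qquad\mathrm{ev}_r(\varphi)=\sum_{k\in\BZ}e^{ik\Phi_r}\varphi(k\ell)\quad\text{for type (b)}~. $$
By the Poisson summation formula, in both cases
\begin{align}\label{eq_Poisson}
\mathrm{ev}_r(\hat f/2\pi)=\int f\,\dd\nu^\circ_{r,x}~.
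\end{align}

\subsection{Wave packets along a field line}
\begin{prop}\label{prop_packet}
For any $L\geq1$, there are linear maps $\CW_r:\CC_c^\infty(-2L,2L)\to\CC^\infty(Y;\BS)$ and a unit vector $\fs\in\BS_x$ with the following properties.
\begin{enumerate}
\item[(i)] If $\varphi$ is supported in $|s|<\delta b/2$, then $\|\CW_r\varphi\|\to\|\varphi\|$ as $r\to\infty$.
\item[(ii)] If $\varphi$ and $\hat f$ belong to $\CC_c^\infty(-L,L)$, then
$$ d_r^{-1/2}\big(f(D_r)\CW_r\varphi\big)(x)=\mathrm{ev}_r\big(f(i\pl_s)\varphi\big)\,\fs+\CO(r^{-1/4})~. $$
\end{enumerate}
\end{prop}
\begin{proof}
(\emph{Step 1: coordinates and frames})\; Take a Darboux chart $\iota_0$ for $\omega$ on a small disk through $x$ transverse to $v$. Put $\iota(s,u)=\phi_s(\iota_0(u))$ for $|s|\leq2L$. After shrinking the disk, $\iota$ is a local diffeomorphism, it is injective on $|s|\leq\delta b/2$, and $\iota(s,u)=x$ only if $u=0$. In these coordinates,
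$$ v=\pl_s~,\qquad\omega=\dd\vartheta~,\qquad\dd{\rm vol}=\Pf^{-1}\dd s\,\dd u~, $$
where $\vartheta=\oh\sum_j(u_{2j-1}\dd u_{2j}-u_{2j}\dd u_{2j-1})$.

The map $\dd u$ identifies $v^\perp$ with $\BR^{2m}$. The metric becomes an inner product on $\BR^{2m}$ which depends on $(s,u)$. The polar decomposition of $\omega$ gives an orthogonal, $\omega$-compatible complex structure $J$. Its $(-i)$-eigenspace has a unique basis of the form
$$ Z^0_j=\pl_{2j-1}+i\sum_k\Xi_{kj}\pl_{2k}~, $$
where $\Xi$ is symmetric and $\re\Xi>0$. The Gram--Schmidt process yields a triangular matrix $X$ with positive diagonal such that
$$ Z_j=\sum_kZ^0_kX_{kj}=e_{2j-1}+ie_{2j} $$
defines an oriented orthonormal frame $(v,e_1,\ldots,e_{2m})$. This frame is a smooth function of the inner product alone. For type (b), it is therefore $\ell$-periodic along $u=0$. Since the inner products form a convex set, it is homotopic there to the framing of \S\ref{sub_lines}.

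The frame identifies $\iota^*\BS$ with $S\otimes\CL$, and makes $\Gamma$ constant. Trivialize $\CL$ so that the connection form of $A_0-ira$ is $-ir\vartheta$ plus an $r$-independent form with no $\dd s$ component. Since $\dv v=-\pl_s\log\Pf$, conjugation by $\Pf^{1/2}$ turns (\ref{eq_even}) into $i\Gamma(\pl_s+C)$, where
\begin{align}\label{eq_C}
C=\oh\sum_{j<k}\langle\nabla_ve_j,e_k\rangle\mc_j\mc_k-\oh\cl(\dd\theta)~.
\end{align}

(\emph{Step 2: expansion of the operator})\; Let $U(s,u)$ be an $S$-valued smooth function, compactly supported in $s$ and Schwartz in $u$. Multiply $r^{m/2}\Pf^{1/2}U(s,r^{1/2}u)$ by a fixed cut-off function in $u$, and push it forward by $\iota$, summing over the preimages. Denote the resulting section by $[U]$. We say that a section $R$ is $\CO_\infty(r^{-1/2})$ if $\|(r^{-1/2}D_r)^kR\|\leq c_kr^{-1/2}$ for all $k$. Taylor expansion of the coefficients at $u=0$ gives
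\begin{align}\label{eq_expand}
D_r[U]=\big[(r^{1/2}\fD_s+\fD')U\big]+\CO_\infty(r^{-1/2})~.
\end{align}
Here $\fD_s=\sum_{j\geq1}\mc_j\nabla^\vartheta_{e_j(s,0)}$, with $\nabla^\vartheta=\dd-i\vartheta$ on $\BR^{2m}$. The operator $\fD'$ is of first order, and its coefficients are polynomials in $u$. Its part commuting with $\Gamma$ is $i\Gamma(\pl_s+C(s,0))$.

(\emph{Step 3: the transverse ground state})\; There is a metaplectic operator $L^2(\BR^{2m})\cong L^2(\BR^m_p)\otimes L^2(\BR^m)$ which turns $\nabla^\vartheta_{2j-1}$ into $\pl/\pl p_j$ and $\nabla^\vartheta_{2j}$ into $-ip_j$. It preserves the Schwartz space. Then $\fD_s$ acts only on $L^2(\BR^m_p)\otimes S$, and its square is a harmonic oscillator there. The kernel on this factor is spanned by $\Omega_s\otimes\fs$. Here $\Omega_s$ is the positive multiple of $\exp(-\oh p^T\Xi(s,0)p)$ with unit norm, and $\fs$ is a unit vector with $\sigma_j\fs=\fs$ for all $j$. The inverse of $\fD_s$ on the orthogonal complement of its kernel preserves the Schwartz space, and is smooth in $s$. It is shown in \S\ref{apx_phase} that
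\begin{align}\label{eq_Berry}
\big\langle(\pl_s+C)(\Omega_s\otimes\fs),\Omega_s\otimes\fs\big\rangle=\tfrac i4\tau~.
\end{align}

The function $(2\pi)^{-m/2}\exp(-\frac14\omega(u,J_xu))\fs$ is a unit vector in $\ker\fD_0$. It therefore equals $\Omega_0\otimes\Omega'\otimes\fs$ for a Schwartz function $\Omega'$. Define
$$ W(s)=\exp\Big(-\frac i4\int_0^s\tau\Big)\,\Omega_s\otimes\Omega'\otimes\fs~. $$
By (\ref{eq_Berry}), $(\pl_s+C)W$ is orthogonal to $\ker\fD_s$. The part of $\fD'$ that anticommutes with $\Gamma$ sends $\varphi W$ into $\{\Gamma=-1\}$, which is also orthogonal to $\ker\fD_s$. We may thus define
$$ \CW_r\varphi=\Big[\varphi W-r^{-1/2}\fD_s^{-1}\big(\fD'(\varphi W)-i\varphi'W\big)\Big]~. $$
Assertion (i) follows from the injectivity of $\iota$ on $|s|\leq\delta b/2$.

(\emph{Step 4: evaluation at $x$})\; By (\ref{eq_expand}), $D_r\CW_r\varphi=\CW_r(i\varphi')+\CO_\infty(r^{-1/2})$. Duhamel's formula gives
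$$ e^{itD_r}\CW_r\varphi=\CW_r(\varphi(\,\cdot-t))+\CO_\infty(r^{-1/2})\qquad\text{for }|t|\leq L~. $$
Hence $R=f(D_r)\CW_r\varphi-\CW_r(f(i\pl_s)\varphi)$ is $\CO_\infty(r^{-1/2})$. By the Cauchy--Schwarz inequality and (\ref{eq_h1}) with $\rho=1$,
$$ |R(x)|\leq cr^{n/4}\big\|\langle r^{-1/2}D_r\rangle^{m+1}R\big\|\leq cr^{m/2-1/4}~. $$

It remains to evaluate $\CW_r\varphi$ at $x$. For type (a), the only preimage of $x$ is the origin, where $W=(2\pi)^{-m/2}\fs$. For type (b), the preimages are the points $(k\ell,0)$. We have $W(k\ell)=\exp(-\frac{ik}4\int_\gamma\tau)W(0)$. The trivializing section of $\CL$ is parallel along $\gamma$, so it returns multiplied by $\exp(ik(\frac r2\int_\gamma a+\fh))$. In both cases, $d_r^{-1/2}(\CW_r\varphi)(x)=\mathrm{ev}_r(\varphi)\fs+\CO(r^{-1/2})$. This proves (ii).
\end{proof}

\subsection{The local spectral measure}
\begin{proof}[Proof of Theorem C(ii) and (iii)]
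Points of type (c) are covered by Proposition \ref{prop_deg}. Fix $x$ of type (a) or (b). Let $g$ be real with $\hat g\in\CC_c^\infty(-\delta b/2,\delta b/2)$, and let $\hat f\in\CC_c^\infty(\BR)$. Choose $L$ so that $\widehat{fg}$ is supported in $(-L,L)$. Put $\varphi=\hat g/2\pi$, and let
$$ K=d_r^{-1/2}g(D_r)(\,\cdot\,,x):\BS_x\to L^2(Y;\BS)~. $$
Its adjoint is $K^*\psi=d_r^{-1/2}(g(D_r)\psi)(x)$.

We compare $K$ with the rank one map $K'=\langle\,\cdot\,,\fs\rangle\CW_r\varphi$, in the Hilbert--Schmidt norm. Each of $\|K\|^2$, $\|K'\|^2$ and $\tr(K^*K')$ converges to $\frac1{2\pi}\int g^2$. This follows from (\ref{eq_short}), Proposition \ref{prop_packet}(i) and Proposition \ref{prop_packet}(ii), respectively. Therefore $\|K-K'\|\to0$. Using Proposition \ref{prop_packet}(ii) again, and then (\ref{eq_Poisson}),
\begin{align*}
d_r^{-1}\int fg^2\,\dd\nu_{r,x}&=\tr\big(K^*f(D_r)K\big)=\tr\big(K^*f(D_r)K'\big)+o(1)\\
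&=\mathrm{ev}_r\big(\widehat{fg^2}/2\pi\big)+o(1)=\int fg^2\,\dd\nu^\circ_{r,x}+o(1)~.
\end{align*}

The measures $d_r^{-1}g^2\nu_{r,x}$ and $g^2\nu^\circ_{r,x}$ have bounded mass. So this relation extends to every continuous $f$ with compact support. Since $g$ can be chosen without zeros on any given compact interval, assertion (ii) holds for compactly supported test functions. By Theorem C(i), it holds for rapidly decreasing ones.

For type (a), the limit measure is even and has no atom at the origin. The integral in (\ref{eq_reduce}) is therefore $o(r^m)$, which proves (iii).
\end{proof}

\subsection{The second term}
\begin{proof}[Proof of Theorem B]
We have $\CR(r)=\int_Yq_r\,\dd{\rm vol}$, where
$$ q_r(x)=\oh\Big(\frac{2\pi}r\Big)^m\big(\eta_r(x)+\nu_{r,x}(\{0\})\big)+\frac{\tau\Pf}{8\pi}~. $$
By Theorem C, $q_r$ is uniformly bounded, and $q_r(x)\to0$ for almost every $x\notin\Pi$.

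Fix $x\in\Pi$. Let $\Sigma^\pm$ be $\Sigma$ with its value at the origin changed to $\pm1$. By (\ref{eq_reduce}),
$$ q_r(x)=\frac{\Pf}{2d_r}\int\Sigma^+(\delta b\lambda)\,\dd\nu_{r,x}+o(1)~. $$
Since $\ell>\delta b$, the periodic function $\Phi\mapsto\oh\sum_j\Sigma^\pm(\delta b(\Phi+2\pi j)/\ell)$ has mean zero, and its $k$-th Fourier coefficient is $(2\pi ik)^{-1}$ for $k\neq0$. These are the Fourier coefficients of $\Theta$. So the function equals the one-sided limit $\Theta(\Phi\pm0)$.

Consider any sequence $r\to\infty$ along which $\Phi_r(x)$ converges to some $\Phi$. The function $\Sigma^+$ is upper semicontinuous, and $\Sigma^-$ is lower semicontinuous. By Theorem C(ii), all limit points of $\ell q_r(x)/\Pf$ along this sequence lie in $[\Theta(\Phi-0),\Theta(\Phi+0)]$. Now $\Theta(y)+\frac y{2\pi}$ is non-decreasing. It follows that for each $\epsilon>0$,
$$ \Theta(\Phi_r-\epsilon)-\frac\epsilon{2\pi}-o(1)\leq\frac{\ell\,q_r(x)}{\Pf}\leq\Theta(\Phi_r+\epsilon)+\frac\epsilon{2\pi}+o(1)~. $$
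By (\ref{eq_length}), $\Pf/\ell$ is bounded. Dominated convergence gives
\begin{align}\label{eq_final}
Q_{-\epsilon}(r)-c\epsilon-o(1)\leq\CR(r)\leq Q_\epsilon(r)+c\epsilon+o(1)~.
\end{align}
Letting $\epsilon$ tend to zero slowly with $r$ proves (i), and (ii) is a special case.

If $\int_\gamma a\neq0$, then $\Phi_r(x)$ is a non-constant affine function of $r$. Hence
$$ \sup_R\int_R^{R+1}|\Theta(\Phi_r\pm\epsilon)-\Theta(\Phi_r)|\,\dd r\to0\qquad\text{as }\epsilon\to0~. $$
Integrating this over $\Pi$ and using (\ref{eq_final}) proves (iii).
\end{proof}

\section{Zero Loci on Contact Three Manifolds}\label{sec_zero}
In this section $m=1$, the form $a$ is contact, and the metric is adapted. Then $D_r=D_0+\frac r2\Gamma$. As in the proof of \cite[Proposition 2.2]{Ts1}, pairing the Weitzenb\"ock formula for $\psi=(\alpha,\beta)$ with $\beta$ gives
$$ \re\langle D_r\psi,D_r\beta\rangle\geq r\|\beta\|^2+\tfrac12\|\nabla\beta\|^2-c\|\psi\|^2~. $$
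Hence, for every smooth $\psi$,
\begin{align}\label{eq_beta}
\|\beta\|^2\leq cr^{-1}\big(\|D_r\psi\|^2+\|\psi\|^2\big)~.
\end{align}
If $D_r\psi=0$ and $\|\psi\|=1$, then $\langle\cl(\dd f)\psi,\psi\rangle=\langle[D_r,f]\psi,\psi\rangle=0$ for every smooth $f$. With (\ref{eq_beta}), this gives
\begin{align}\label{eq_inv}
\int_Yv(f)\,|\psi|^2=\CO\big(r^{-1/2}\|f\|_{\CC^1}\big)~.
\end{align}

\subsection{The argument of an analytic function}
We control the zero locus by holomorphic extension, following Donnelly and Fefferman \cite{DF}.

\begin{lem}\label{lem_arg}
Let $F$ be holomorphic on the polydisk of radius $2$ in $\BC^3$, with $|F|\leq1$. If $\max_{[-1,1]^3}|F|\geq e^{-M}$, then $\int_{[-1,1]^3}|\im(\dd F/F)|\leq cM$.
\end{lem}
\begin{proof}
Let $f\not\equiv0$ be holomorphic on $|z|<2$, with $|f|\leq1$. We claim that for all $t_0\in[-1,1]$,
$$ \int_{-1}^1\big|\im(f'/f)\big|\,\dd t+\int_{-1}^1\big|\log|f|\big|\,\dd t\leq c\,\big|\log|f(t_0)|\big|~. $$
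Write $f$ as a Blaschke product times $e^{-g}$ with $\re g\geq0$. For $e^{-g}$ the claim follows from Harnack's inequality. For the Blaschke factor with zero $z_0$, the left hand side is at most $c(2-|z_0|)$, while $|\log|f(t_0)||\geq(2-|z_0|)/c$. Summing over the factors proves the claim.

Apply the bound on the second integral in each variable in turn. It gives $\int_{[-1,1]^3}|\log|F||\leq cM$. Then apply the bound on the first integral on each line parallel to an axis, and average over $t_0$.
\end{proof}

\subsection{Distribution of the zero loci}
\begin{proof}[Proof of Theorem D]
(\emph{Assertion} (i))\; The invariance of $\fm$ follows from (\ref{eq_inv}).

Let $p\in Y$, and let $\rho$ be small. Near $p$, choose analytic coordinates, an analytic frame with $e_0=v$, and a gauge in which $A_0$ is analytic. A further gauge change replaces $a$ by $a-a(p)$. Dilate the ball of radius $\rho$ to unit size. The equation $D_r\psi=0$ becomes
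$$ (D'-iM\cl(a'))\psi=0~,\qquad M=r\rho^2~. $$
The coefficients of $D'$ and $a'$ are holomorphic and bounded on the complex unit ball, uniformly in $p$, $\rho$ and $r$. The function $e^{M(t_1+it_2)}\psi$ is annihilated by the elliptic operator
$$ (D'-\cl(a')\pl_{t_2})^2-\pl_{t_1}^2-\pl_{t_2}^2~, $$
which does not depend on $M$. By the interior analytic estimates for elliptic systems \cite{MN}, a solution on the unit ball extends holomorphically to a polydisk of uniform size, where it is bounded by $c$ times its $L^2$ norm. So there is a constant $c_0>0$ such that $\psi$ extends to the polydisk of radius $2c_0\rho$ about $p$, with $|\psi|\leq c\rho^{-3/2}e^{r\rho^2}\|\psi\|$. By Lemma \ref{lem_arg}, $\im(\dd\alpha_j/\alpha_j)$ is locally integrable, and $Z(\alpha_j)$ is well defined for large $j$.

Let $p$ lie in the support of $\fm$, and let $I$ be the cube of side $2c_0\rho$ centered at $p$. By (\ref{eq_beta}), $\max_I|\alpha_j|$ stays away from zero as $j\to\infty$. Consider the globally defined $1$-form $\xi_j=\im(\nabla\alpha_j/\alpha_j)$, where $\nabla$ is the induced connection on the line bundle $\{\Gamma=1\}$. In the above gauge its connection form is $\CO(r_j\rho+1)$ on $I$. Lemma \ref{lem_arg} gives
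$$ \limsup_{j\to\infty}r_j^{-1}\int_I|\xi_j|\leq c\rho^4~. $$
The support of $\fm$ is covered by $c\rho^{-3}$ such cubes, and $\rho$ is arbitrary. Hence $r_j^{-1}\xi_j\to0$ in $L^1$ on the support. Finally, $2\pi Z(\alpha_j)-\dd\xi_j$ is $i$ times the curvature of $\nabla$, which is $\frac{r_j}2\dd a+\CO(1)$. This proves (i).

(\emph{Assertion} (ii))\; For large $r$, all zero crossings are positive \cite[Proposition 2.2]{Ts1}. By (\ref{eq_APS}) and Theorem B, the number $N_R$ of indices with $r_j\leq R$ is therefore comparable to $R^2$.

Let $\mathcal Z$ be the span of the $\psi_j$ with $R\leq r_j<R+1$. The kernels of $D_r$ for different $r$ are orthogonal for the form $\langle\Gamma\,\cdot\,,\cdot\,\rangle$. This form is positive on each kernel by (\ref{eq_beta}), and thus on $\mathcal Z$. Let $M$ be the maximum of $\|\psi\|^2/\langle\Gamma\psi,\psi\rangle$ on $\mathcal Z$. Since $\Gamma D_R\psi_j=-\oh(r_j-R)\psi_j$, we have $\|D_R\psi\|^2\leq M\langle\Gamma\psi,\psi\rangle$ on $\mathcal Z$. Now $\|\psi\|^2=\langle\Gamma\psi,\psi\rangle+2\|\beta\|^2$, so (\ref{eq_beta}) gives $M\leq1+cM/R$. Hence $M\leq2$ for large $R$, and $\|\sum t_j\psi_j\|^2\leq2\sum|t_j|^2$.

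Let $\pr$ be the spectral projection of $D_R$ on $[-1,1]$. By duality and Theorem C(i),
\begin{align}\label{eq_Bessel}
\sum_{R\leq r_j<R+1}|(\pr\psi_j)(x)|^2\leq2\nu_{R,x}([-1,1])\leq cR~.
\end{align}
Moreover $(D_R+\oh(r_j-R))\psi_j=(r_j-R)\beta_j$, so $\|\psi_j-\pr\psi_j\|\leq cR^{-1/2}$.

Let $f$ be smooth with mean zero, and let $f_L$ be its average along the Reeb flow over the time interval $[0,L]$. By (\ref{eq_inv}), $\int(f-f_L)|\psi_j|^2\to0$. With (\ref{eq_Bessel}), this gives
$$ \limsup_{R\to\infty}\frac1{N_R}\sum_{r_j\leq R}\Big|\int_Yf|\psi_j|^2\Big|\leq c\|f_L\|_{L^1}~. $$
By ergodicity, the right hand side tends to zero as $L\to\infty$. A diagonal argument over a countable dense set of $f$ yields a subsequence of density one for which $\fm$ is the normalized volume. Assertion (i) applies to it.
\end{proof}

\appendix
\section{~}
\subsection{The first variation of the heat trace}\label{apx_variation}
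This subsection proves (\ref{eq_first}). Write $z=y_0$, and let $t$ be the square of the length parameter in (\ref{eq_first}). By (\ref{eq_orders}), $\pl_h\CD_h|_{h=0}=E=-i\cl(\xi)$, where $\xi$ is the quadratic part of $\ma$. Since $E$ vanishes at the origin, $\pl_hG_1$ at $h=0$ equals
\begin{align}\label{eq_I}
I(\xi)=-t^\oh\int_0^t\tr\Big(\CD_0e^{-(t-s)\CD_0^2}\{\CD_0,E\}e^{-s\CD_0^2}\Big)(0,0)\,\dd s~.
\end{align}
Both $I(\xi)$ and the numbers $\ft_j$ of (\ref{eq_tj}) are linear in $\xi$. They are invariant under the torus which rotates the planes $u_j$. They also vanish on exact forms. For $I$ this is because $\xi=\dd f$ changes a function of $\CD_0$ by its commutator with $if$, and that commutator vanishes on the diagonal. Modulo exact forms, the torus invariant quadratic $1$-forms are spanned by
$$ \xi_j=|u_j|^2\dd z~,\qquad\xi_j'=z(y_{2j-1}\dd y_{2j}-y_{2j}\dd y_{2j-1})~. $$
For these, $\ft_i(\xi_j)=-4\delta_{ij}$ and $\ft_i(\xi_j')=0$.

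Choose the matrices $\mc_j$ real for odd $j$ and imaginary for even $j$. Let $\varpi$ reverse the signs of $y_2,y_4,\ldots,y_{2m}$. The antiunitary map $\psi\mapsto\Gamma\,\overline{\psi\circ\varpi}$ anticommutes with $\CD_0$ and with $-i\cl(\xi_j')$. Therefore $G_1$ vanishes at $h=0$, and $I(\xi_j')=0$.

For $\xi_j$, put $q=|u_j|^2$, so that $E=q\Gamma$. Write $\CD_0=\zeta\Gamma+\CD_\perp$ with $\zeta=i\pl_z$. Then $\{\CD_0,E\}=2\zeta q+\cl(\dd q)\Gamma$. After the Fourier transform in $z$, the terms which are odd in $\zeta$ drop out. The integration in $\zeta$ gives a factor $(4\pi t)^{-1/2}$, and replaces $2\zeta^2$ by $1/t$. By (\ref{eq_Mehler}), each plane $u_i$ with $i\neq j$ contributes a factor $b_i/2\pi$. The part of $\CD_\perp$ in such a plane contributes nothing, because its kernel is odd in $u_i$.

In the plane $u_j$, drop the index $j$ and put $s'=t-s$. From (\ref{eq_Mehler}),
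\begin{gather*}
\int k_{s'}(u)k_s(u)|u|^2\dd u=k_t(0)M(s)~,\qquad M(s)=\frac{4\sinh(bs)\sinh(bs')}{b\sinh(bt)}~,\\
\big(\CD_\perp e^{-s'\CD_\perp^2}\big)(0,u)=\frac{b\,k_{s'}(u)}{2\sinh(bs')}\cl(u)~.
\end{gather*}
The term $2\zeta q$ thus contributes $\frac b{2\pi}M(s)/t$. Since $\cl(u)\cl(\dd q)=-2|u|^2$, the term $\cl(\dd q)\Gamma$ contributes $-\frac b{2\pi}\cdot4\sinh^2(bs)/\sinh^2(bt)$. With $y=bt$,
$$ \int_0^t\frac{M(s)}t\,\dd s=\frac2b\Big(\coth y-\frac1y\Big)~,\qquad\int_0^t\frac{4\sinh^2(bs)}{\sinh^2y}\,\dd s=\frac2b\Big(\coth y-\frac y{\sinh^2y}\Big)~. $$
Their difference is $-2t\Lambda'(y)$. Substituting into (\ref{eq_I}) gives
$$ I(\xi_j)=\frac{\Pf}{\sqrt\pi(2\pi)^m}\,t\,\Lambda'(tb_j)~. $$
Since $I(\xi)=-\frac14\sum_j\ft_jI(\xi_j)$, this is (\ref{eq_first}).

\subsection{The phase of the ground state}\label{apx_phase}
This subsection proves (\ref{eq_Berry}). A dot denotes $\pl_s$ along $u=0$. Regard the $e_j$ as vectors in $\BR^{2m}$, and put
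$$ \varrho=\oh\sum_j\big(\langle\dot e_{2j-1},e_{2j}\rangle-\langle\dot e_{2j},e_{2j-1}\rangle\big)~. $$
The sum defining $\tau$ is the same in every orthonormal frame with $e_{2j}=Je_{2j-1}$. Since $\nabla_ve_j=[v,e_j]+\nabla_{e_j}v$, we have $\sum_j\langle\nabla_ve_{2j-1},e_{2j}\rangle=\varrho+\oh\tau$. Moreover $\mc_{2j-1}\mc_{2j}\fs=-i\fs$, while $\langle\mc_j\mc_k\fs,\fs\rangle=0$ for all other pairs $j<k$. By (\ref{eq_C}),
\begin{align}\label{eq_fermi}
\langle C\fs,\fs\rangle=-\tfrac i2\big(\varrho+\tfrac12\tau\big)+\tfrac i2\tau=-\tfrac i2\varrho+\tfrac i4\tau~.
\end{align}

Write $\dot Z=ZP+\bar ZP'$ with $m\times m$ matrices $P$ and $P'$. Then $\im\tr P=-\varrho$. The odd and even components of this equation are
$$ \dot X=XP+\bar XP'~,\qquad\dot\Xi X+\Xi\dot X=\Xi XP-\bar\Xi\bar XP'~. $$
They give $\dot\Xi X=-2(\re\Xi)(\dot X-XP)$. Since $\det X>0$, it follows that $\im\tr((\re\Xi)^{-1}\dot\Xi)=-2\varrho$. The Gaussian $|\Omega_s|^2$ has covariance $\oh(\re\Xi)^{-1}$. Hence
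\begin{align}\label{eq_bose}
\langle\dot\Omega_s,\Omega_s\rangle=-\tfrac i4\im\tr\big((\re\Xi)^{-1}\dot\Xi\big)=\tfrac i2\varrho~.
\end{align}
The sum of (\ref{eq_fermi}) and (\ref{eq_bose}) is (\ref{eq_Berry}). The cancellation of $\varrho$ is the one that makes the half-form connection of geometric quantization flat; compare \cite{KW}.

\end{document}
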